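# Stability of the torus rigidity theorem in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$. We prove that Riemannian $n$-tori with bounded volume, stable systole bounded below, and $\|R^-\|_{L^{n/2}}\to0$ subconverge to a flat torus after removing domains whose boundary areas tend to zero. The convergence is $C^0$, measured Gromov–Hausdorff and intrinsic flat. No Ricci, entropy or isoperimetric bound is assumed. A scale-invariant version holds for all closed manifolds that map to the torus with nonzero degree and bounded $n$-energy.

## 1. Introduction

By Schoen–Yau and Gromov–Lawson, a torus with scalar curvature $R\ge0$ is flat. Gromov [G, §5.4] conjectured that tori with $R\ge-\varepsilon$, "when properly normalized", subconverge to flat tori in some weak sense as $\varepsilon\to0$.

Thin wells and bubbles rule out Gromov–Hausdorff convergence. Sormani [So] proposed an intrinsic flat version, assuming a lower bound on the areas of minimal surfaces. Cabrera Pacheco, Ketterer and Perales [CKP] proved it for a class of graphical tori, but Kazaras and Xu [KX] disproved it in general. We therefore use convergence after excision, as Dong and Song [DS] did for the positive mass theorem.

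**Definition.** $(M_i,g_i)$ *converges after excision* to a flat torus $T$ if there are compact connected smooth domains $\Omega_i\subset M_i$ and smooth embeddings $\iota_i:\Omega_i\to T$ such that

- **(a)** $\operatorname{area}(\partial\Omega_i)\to0$ and $\operatorname{vol}(T\setminus\iota_i\Omega_i)\to0$;
- **(b)** $\sup_{\Omega_i}|\iota_i^*g_T-g_i|_{g_i}\to0$;
- **(c)** $\sup_{x,y\in\Omega_i}|d_{\Omega_i}(x,y)-d_T(\iota_ix,\iota_iy)|\to0$, where $d_{\Omega_i}$ is the length metric of $\Omega_i$.

These conditions imply that $(\Omega_i,d_{\Omega_i})\to T$ in the measured Gromov–Hausdorff and intrinsic flat senses, with convergence of volume (§7). Write $R^-=\max(-R,0)$ and $\mathbb T^n=\mathbb R^n/\mathbb Z^n$.

**Theorem 1.** Let $n\ge3$. Let $(M_i,g_i)$ be closed oriented $n$-manifolds with smooth maps $F_i:M_i\to\mathbb T^n$ of nonzero degree. Suppose
$$\sup_i\int_{M_i}|dF_i|^n<\infty,\qquad \int_{M_i}(R_{g_i}^-)^{n/2}\to0 .$$
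Then, along a subsequence and for suitable constants $c_i>0$, the manifolds $(M_i,c_ig_i)$ converge after excision to a flat torus $T=\mathbb R^n/\Gamma$ with a constant metric, where $\Gamma\subset\mathbb Z^n$ has finite index. The composition $\Omega_i\to T\to\mathbb T^n$ is homotopic to $F_i|_{\Omega_i}$.

If also $\operatorname{vol}(g_i)$ and $\int|dF_i|^p$ are bounded for some $p>n$, one can take $c_i=1$.

Both displayed hypotheses are scale invariant. The first is conformally invariant and plays the role of Gromov's normalization. Some normalization is needed, because flat tori themselves degenerate.

**Corollary 2.** Let $g_i$ be metrics on the $n$-torus, $n\ge3$, with
$$\operatorname{vol}(g_i)\le V_0,\qquad \operatorname{stsys}_1(g_i)\ge\sigma_0>0,\qquad \|R^-_{g_i}\|_{L^{n/2}}\to0 .$$
The last condition holds, for example, if $R_{g_i}\ge-1/i$. Then a subsequence converges after excision to a flat torus. If the Cheeger constants are also bounded below, the excised volume tends to zero.

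Here $\operatorname{stsys}_1$ is the least stable norm of a nonzero class in $H_1(\,\cdot\,;\mathbb Z)$. Excision cannot be omitted, and the excised volume need not be small in general, since one can attach round spheres through thin Gromov–Lawson tunnels.

### Previous results

The earlier torus stability theorems known to me need special structure or further analytic control.

- Graphs, warped products and conformal metrics are treated in [CKP], [AH], [A] and [CL].
- Lee, Naber and Neumayer [LNN] prove $d_p$-convergence under an almost Euclidean entropy bound.
- Integral or pointwise Ricci bounds are assumed in [ABK] and [HK], and by Bryden and Xie [BX].
- The closest result is that of Bryden and Chen [BC]. They prove convergence in the Dong–Song sense for $n=3$ when $\|R^-\|_{L^2}\to0$. They assume bounds on the volume, the stable 1- and 2-systoles, the Cheeger constant and a covering constant.

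Corollary 2 contains the theorem of [BC] and holds in every dimension. Its first assertion needs only the first two of their five bounds.

For the positive mass theorem, stability after excision is due to Dong and Song [DS] for $n=3$, and to Wang and Zhang [WZ] in all dimensions. There the asymptotic end locates the flat region and forces the coordinates to be nondegenerate and injective. A torus has no end, so these three facts need new arguments.

### Method and credits

Section 2 bounds from below the volume of the set where a weighted scalar curvature is small. The method, an ordered family of $\mu$-bubbles whose lapse enters both the curvature identity and the coarea formula, is used in [O] for a related degree estimate. Singular sets are shielded in the spirit of [BH, BW]. We prove the version we need in full.

Sections 3 and 4 find almost flat regions immersed in the torus. They use weighted graph deformations, which go back to Schoen–Yau's Jang identity and are iterated in [O]. Graphs are used to control Hessians in [WZ].

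The almost flat regions could still be branched covers, branching at arbitrarily small scales. Sections 5 and 6 produce an unbranched one, using the spectral gap of the harmonic oscillator. Section 7 ends with an excision lemma of Dong–Song type.

## 2. A volume inequality

For a metric $g$ and a function $w$, put
$$S(g,w)=R_g-2\Delta w-|\nabla w|^2,\qquad \Delta_w=\Delta+\langle\nabla w,\nabla\,\cdot\,\rangle .$$
Then
$$S(g,w+f)=S(g,w)-2\Delta_wf-|\nabla f|^2,\qquad S(g,w+2\log\phi)=S(g,w)-4\Delta_w\phi/\phi. \tag{2.1}$$

Let $\Sigma$ be a hypersurface with unit normal $\nu$, second fundamental form $A$ and mean curvature $H=\operatorname{div}\nu$. Put $H_w=H+\partial_\nu w$. Its variation under normal speed $\alpha$ is
$$\delta_\alpha H_w=-\Delta^\Sigma_w\alpha-\big(|A|^2+\operatorname{Ric}(\nu,\nu)-\nabla^2w(\nu,\nu)\big)\alpha. \tag{2.2}$$
The Gauss equation and the identity $\Delta w=\Delta^\Sigma w+\nabla^2w(\nu,\nu)+H\partial_\nu w$ give, for $\alpha>0$,
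$$S(g|_\Sigma,w+\log\alpha)=S(g,w)+H_w^2+|A|^2+|\nabla\log\alpha|^2+2\,\delta_\alpha H_w/\alpha. \tag{2.3}$$

Let $\|\cdot\|_1$ denote the sum of the singular values of a linear map.

**Theorem 3.** Let $(M^n,g)$ be closed and oriented, $w\in C^\infty(M)$, and $F:M\to T$ a smooth map to a flat $n$-torus. For every $s>0$,
$$\int_M\Big(\tfrac1n\|dF\|_1-s\,S(g,w)\Big)_+^n\,d\mathrm{vol}_g\ \ge\ |\deg F|\operatorname{vol}(T).$$

We prove a local version. Call $(X^m,g,w,\Phi)$ *admissible* if $X$ is oriented and without boundary, $S=S(g,w)$ is bounded below, $\Phi:X\to\mathbb R^m$ is smooth and proper, and $|d\Phi|=o(|\Phi|^2)$ as $|\Phi|\to\infty$.

**Proposition 4.** For admissible data and a compact box $U\subset\mathbb R^m$, put $\mathcal R=S+\operatorname{dist}(\Phi,U)^2-2\|d\Phi\|_1$. Then
$$\int_X(\mathcal R^-/2m)^m\,d\mathrm{vol}_g\ge|\deg\Phi|\,|U| .$$

To deduce Theorem 3, lift $F$ to a proper map $\tilde F$ from the induced cover of $M$ to $\mathbb R^n$. Take $\Phi=\tau\tilde F$ with $\tau=1/(2ns)$, and $U=[-\tau\rho,\tau\rho]^n$. Then $\mathcal R^-\le(2\tau\|dF\|_1-S)_+$, and $\mathcal R^-$ vanishes outside $\tilde F^{-1}([-\rho-C,\rho+C]^n)$. Divide by $\rho^n$ and let $\rho\to\infty$.

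*Proof of Proposition 4.*

**Step 1: truncation.** Fix an odd increasing diffeomorphism $\beta:(-1,1)\to\mathbb R$ with $|\beta(t)|\ge|t|$, with $\beta(t)=t$ for $|t|\le\frac12$, and with $\beta(t)=(1-t)^{-2}$ near $1$. Then $\beta'\le C(1+|\beta|)^{3/2}$.

On $X_B=\{|\Phi|_\infty<B\}$ put $\tilde\Phi_k=B\beta(\Phi_k/B)$. This map is proper and has the same degree as $\Phi$. Where $|\Phi|_\infty\ge B/2$ we have $|d\tilde\Phi|\le o(1)|\tilde\Phi|^2$ as $B\to\infty$. So for large $B$, replacing $\Phi$ by $\tilde\Phi$ does not change $\mathcal R^-$, which is supported in $X_{B/2}$. Fix such a $B$ and put $G=(\mathcal R^-/2m)^m$.

**Step 2: the case $m=1$.** On at least $|\deg\Phi|$ components of $X_B$, suitably parametrized by arclength, $\tilde\Phi$ runs from $-\infty$ to $+\infty$. So does $v=\tilde\Phi+w'$, since $w'$ is bounded on $X_B$. Where $v\in U$ we have $\operatorname{dist}(\tilde\Phi,U)\le|w'|$, and hence $\mathcal R\le-2v'$. Each such component therefore contributes at least $|U|$.

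**Step 3: a monotone family.** Let $m\ge2$ and assume the result in dimension $d=m-1$. Write $U=I\times U'$ and $\Phi=(\Phi_1,\Phi')$. Let $D=\{|\Phi_1|<B,\ |\Phi'|_\infty<2B\}$. For $t\in I$, let $E_t\subset D$ minimize
$$\int_{D\cap\partial^*E}e^w+\int_D(1_E-1_{\{\Phi_1<0\}})(\tilde\Phi_1-t)e^w .$$
Minimizers exist by BV compactness and Fatou's lemma. Comparison with unions and intersections gives $E_t\subset E_{t'}$ for $t<t'$.

We use the standard regularity theory of almost minimizing boundaries [Ma, Part III]. The boundary $\partial E_t\cap D$ is smooth outside a closed set of dimension at most $m-8$, and there $H_w=t-\tilde\Phi_1$. Convergence in $L^1$ of such sets is graphical and $C^{1,\alpha}$ near regular points of the limit. In particular, limits of singular points are singular.

The set $N=\partial E_t\cap D\cap\{|\Phi'|_\infty\le B\}$ is compact. Indeed, suppose $x\in N$ has $\Phi_1(x)$ close to $B$. For $r=c(B-\Phi_1(x))$, the ball $B(x,r)$ lies in $D$, and $\tilde\Phi_1-t\ge cr^{-2}$ on it. Let $V(\rho)=\operatorname{vol}(E_t\cap B(x,\rho))$. Removing $B(x,\rho)$ from $E_t$ gives
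$$\operatorname{Per}(E_t\cap B(x,\rho))+cr^{-2}V(\rho)\le CV'(\rho)\quad\text{for a.e. }\rho<r.$$
The isoperimetric inequality yields $V(r)\ge cr^m$, while $V'\le Cr^{m-1}$ yields $V(r)\le Cr^{m+1}$. So $r$ is bounded below. Near $\Phi_1=-B$, argue with the complement.

Let $K\subset N$ be the singular set and $\Sigma=(N\setminus K)\cap X_B$. The set $\tilde\Phi'(K\cap X_B)$ is closed and null. Fix a point $y$ outside it.

The degree of $\tilde\Phi'|_\Sigma$ at $y$ is $\pm\deg\Phi$. To see this, take a $d$-form $\omega$ of integral one supported near $y$. Take a smooth function $\kappa$ equal to $1$ near $-\infty$ and $0$ near $+\infty$. Then apply Stokes' theorem to the compactly supported form $(1_{E_t}-\kappa(\tilde\Phi_1))\,\tilde\Phi'^*\omega$.

**Step 4: the lapse.** Choose $t$ in the interior of $I$ at which the monotone functions $\operatorname{vol}(E_t)$ and $\int_{E_t}G$ are differentiable, with the second derivative-quotient limit satisfying $\frac{d}{dt}\int_{E_t}G\le|I|^{-1}\int_XG$.

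As $\sigma\downarrow0$, the boundary $\partial E_{t+\sigma}$ is a normal graph over any given compact subset of $\Sigma$. The graph functions satisfy $f_\sigma\ge0$, and $f_\sigma\to0$ smoothly by Schauder estimates. Subtracting the mean curvature equations gives linear elliptic equations $L_\sigma f_\sigma=\sigma$ with smoothly convergent coefficients.

Differentiability of the volume bounds $f_\sigma/\sigma$ in $L^1_{loc}$. By interior estimates, a subsequence converges smoothly to a function $\alpha\ge0$ with
$$\delta_\alpha H_w+\alpha\,\partial_\nu\tilde\Phi_1=1,\qquad \int_\Sigma G\alpha\le|I|^{-1}\int_XG. \tag{2.4}$$
By (2.2), $\alpha$ cannot vanish.

Put $S'=S(g|_\Sigma,w+\log\alpha)$. By (2.3) and compactness of $N$, the function $S'-|\nabla\log\alpha|^2$ is bounded below. Since $\|d\tilde\Phi\|_1\ge|\partial_\nu\tilde\Phi_1|+\|d(\tilde\Phi'|_\Sigma)\|_1$, we also get
$$S'-|\nabla\log\alpha|^2+\operatorname{dist}(\tilde\Phi',U')^2-2\|d(\tilde\Phi'|_\Sigma)\|_1\ \ge\ -\mathcal R^-+2/\alpha. \tag{2.5}$$

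We claim that
$$|\deg\Phi|\,|U'|\le\int_\Sigma\big((\mathcal R^--2/\alpha)_+/2d\big)^d. \tag{2.6}$$
By the AM–GM inequality, the integrand times $1/\alpha$ is at most $G$. So (2.4) and (2.6) finish the induction. If $K=\emptyset$, then $(\Sigma,g,w+\log\alpha,\tilde\Phi')$ is admissible, and (2.6) follows from (2.5).

**Step 5: shielding the singular set.** Suppose $K\neq\emptyset$, so that $d\ge7$.

First, $K$ has upper Minkowski dimension at most $d-7$. Fix $s>d-7$. Blow-ups of $E_t$ at points of $K$ subconverge to Euclidean minimizers, whose singular sets are closed and $\mathcal H^s$-null. By compactness there are $r_0,\theta>0$ with the following property. For $x\in K$ and $r\le r_0$, the set $K\cap B(x,r)$ is covered by balls centred on $K$ with radii $r_j\in[\theta r,r/2]$ and $\sum r_j^s\le r^s$. Iterating until the radii fall below $\delta$ covers $K$ by $C\delta^{-s}$ balls of radius $\delta$.

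Embed a neighbourhood of $N$ isometrically in a Euclidean space. There $\Sigma$ has bounded mean curvature. Choose $2^{-j}$-dense sets $K_j\subset K$ with $\#K_j\le C2^{j(d-13/2)}$, and put
$$\psi(x)=\sum_{j\ge0}2^{-j(d-6)}\sum_{p\in K_j}|x-p|^{3-d}.$$
The coefficients have finite sum, and $\Delta_w^\Sigma|x-p|^{3-d}\le-c|x-p|^{1-d}+C$. Using Jensen's inequality for the last estimate below, we obtain
$$\psi\ge c\operatorname{dist}(\cdot,K)^{-3},\qquad|\nabla\log\psi|\le C\psi^{1/3},\qquad-\Delta^\Sigma_w\psi\ge c\psi^{1+2/(d-3)}-C. \tag{2.7}$$

For $\eta>0$ let $\zeta=1+\eta\psi$. Then $-\Delta_w^\Sigma\zeta/\zeta\ge-C\eta$, and this function tends to $+\infty$ at $K$. By (2.1), the weight $w''=w+\log\alpha+\frac12\log\zeta$ satisfies
$$S(g|_\Sigma,w'')\ge S'-|\nabla\log\alpha|^2-\Delta^\Sigma_w\zeta/\zeta+\tfrac12|\nabla\log\zeta|^2. \tag{2.8}$$

Fix a smooth nondecreasing function $\vartheta$ with $\vartheta=1$ on $[0,1]$ and $t\vartheta'\le\vartheta/2$, with equality for $t\ge2$. For large $\Lambda$ put
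$$\mu=\vartheta(\zeta/\Lambda),\qquad\Psi=y+\mu(\tilde\Phi'-y),\qquad\rho=|\Psi-y| .$$
The set $\{\zeta\ge\Lambda\}$ lies near $K$, where $|\tilde\Phi'-y|\ge c$. On this set, with $C$ independent of $\Lambda$,
$$2\|d\Psi\|_1\le C\rho^{3/2}+2\rho|\nabla\log\mu|\le C\rho^{3/2}+\tfrac12\rho^2+\tfrac12|\nabla\log\zeta|^2 .$$
Let $\mathcal R''$ be the quantity $\mathcal R$ for the data $(\Sigma,g,w'',\Psi)$ and the box $U'$. On $\{\zeta\ge\Lambda\}$ we get $\mathcal R''\ge-C-\Delta_w^\Sigma\zeta/\zeta$, which is positive for large $\Lambda$. Elsewhere $\Psi=\tilde\Phi'$, and $\mathcal R''\ge-\mathcal R^-+2/\alpha-C\eta$ by (2.5) and (2.8).

The map $\Psi$ is proper. It has the same degree at $y$ as $\tilde\Phi'$, and (2.7) gives $|d\Psi|\le C(1+\rho)^{5/3}$. So these data are admissible. Apply the inductive hypothesis and let $\eta\to0$. Since $\Sigma$ has finite area, (2.6) follows. ∎

## 3. Graph metrics

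Let $(M,\gamma)$ be closed with weight $w$, and let $\operatorname{div}$ be the divergence for the measure $e^wd\mathrm{vol}_\gamma$. For a closed 1-form $\omega$ put
$$W=\sqrt{1+|\omega|^2},\quad X=\omega^\sharp/W,\quad A=\nabla\omega/W,\quad\gamma'=\gamma+\omega^2,\quad w'=w-\log W .$$
The weighted measure is unchanged by this deformation.

**Lemma 5.** We have
$$S(\gamma',w')\ge S(\gamma,w)+|A|_{\gamma'}^2+(\operatorname{div}X)^2+2X(\operatorname{div}X). \tag{3.1}$$
Given a closed 1-form $\theta$ and smooth functions $\tau>0$ and $\sigma$, there is a smooth $f$ such that $\omega=\theta+df$ solves
$$\operatorname{div}X=\tau f-\sigma/W. \tag{3.2}$$

*Proof.* Locally $\gamma'$ is the metric of the graph of a primitive of $\omega$ in $M\times\mathbb R$. For the upward normal, $H_w=-\operatorname{div}X$. Vertical translation preserves $H_w$ and has normal speed $\alpha=1/W$, and its tangential part projects to $\alpha X$. Hence $\delta_\alpha H_w=\alpha X(\operatorname{div}X)$, and (2.3) gives (3.1).

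For (3.2), use the continuity method with data $(t\theta,t\sigma)$. The linearization is invertible because $\tau>0$. The maximum principle bounds $f$. At a maximum of $W$, (2.2) gives $X(\operatorname{div}X)\le C$, while (3.2) gives $X(\operatorname{div}X)\ge\tau W-C$. So $W$ is bounded, and standard quasilinear estimates [GT, Ch. 13] complete the proof. ∎

If $\sigma=0$ and $\tau$ is constant, then $X(f)=\langle\omega,\omega-\theta\rangle/W$, so
$$S(\gamma',w')\ge S(\gamma,w)+|A|^2_{\gamma'}+2\tau(W-1-|\theta|_\gamma). \tag{3.3}$$

**Conventions.** We now begin the proof of Theorem 1. We usually suppress the index $i$, and we pass to subsequences freely. Limits are taken as $i\to\infty$, and $c,C$ are independent of $i$. After scaling, $\operatorname{vol}(g_i)\le C$. Choose $\varepsilon=\varepsilon_i\in(0,1)$ with $\varepsilon\to0$ and $\|R^-_{g_i}\|_{n/2}/\varepsilon\to0$.

### A conformal change

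Choose a smooth function $V$ with $1\le V-|dF|^2-R^-_{g_i}/\varepsilon\le2$. Then $\int V^{n/2}\le C$. Constant sub- and supersolutions give a solution $v\ge1$ of
$$\tfrac{4(n-1)}{n-2}\Delta_{g_i}v=\varepsilon v\,(v^{4/(n-2)}-V). \tag{3.4}$$
Put $g=v^{4/(n-2)}g_i$ and $\mathfrak m=\mathrm{vol}_g$. The conformal change formula gives the first estimate below. Multiplying (3.4) by $v$ and using Hölder's inequality gives the other two:
$$R_g\ge\varepsilon|dF|_g^2-\varepsilon,\qquad\mathfrak m(M)\le C,\qquad\int|d\log v|_g^2\,d\mathfrak m\le C\varepsilon. \tag{3.5}$$

### Iterated graphs

Let $L$ be a large integer, chosen below independently of $i$. Starting from $(g,0)$, we apply Lemma 5 with $\sigma=0$ in rounds $j=0,\dots,L$. Each round has steps $k=1,\dots,n$, and each step uses the metric and weight produced by the previous one.

- In round $0$, take $\theta=dF_k$ and $\tau=\varepsilon$.
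- In round $j\ge1$, take $\theta=L\omega_{j-1,k}$ and $\tau=\varepsilon/L$.

Denote the resulting quantities by $\omega_{j,k},W_{j,k},A_{j,k}$. Let $\gamma_j$ be the metric after round $j$, and let $(\gamma,w)$ be the final metric and weight. The weighted measure is always $\mathfrak m$.

The forms $\omega_{j,k}$ are the components of $dZ_j$, for a map $Z_j:M\to\mathbb R^n/L^j\mathbb Z^n$ homotopic to $L^jF$. This map is 1-Lipschitz for $\gamma_j$. Call $Z_j$ *degenerate* at $x$ if its least singular value for $\gamma_j$ is below $\frac12$. Always $\sum_k|\omega_{j,k}|_{\gamma_j}\le n$, and at degenerate points
$$\textstyle\sum_k|\omega_{j,k}|_{\gamma_j}\le\sqrt{n(n-3/4)}\le n-\frac38 .$$

Let $q(x)$ be the number of $j<L$ for which $Z_j$ is degenerate at $x$. Put $a=\sum|A_{j,k}|^2$. Put $\tilde W_{0,k}=W_{0,k}$, and $\tilde W_{j,k}=W_{j,k}/L$ for $j\ge1$. Summing (3.3) and using (3.5) gives
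$$S(\gamma,w)\ge a+\varepsilon\Big(2\sum_{j,k}(\tilde W_{j,k}-1)+\tfrac34q-3n-1\Big).$$

Solve $-4\Delta^\gamma_w\phi+a\phi=\varepsilon(1-\phi)$. Then $0<\phi\le1$ and
$$\int(4|d\phi|_\gamma^2+a\phi^2)\,d\mathfrak m\le C\varepsilon. \tag{3.6}$$
For $\bar w=w+2\log\phi$, formula (2.1) gives
$$S(\gamma,\bar w)\ge\varepsilon(\mathcal B-3n-2),\qquad\text{where }\ \mathcal B=2\sum_{j,k}(\tilde W_{j,k}-1)+\tfrac34q+\phi^{-1}. \tag{3.7}$$

### The good set

The following density will bound the integrand of Theorem 3:
$$\mathcal D=(3n+8-\mathcal B)_+^{n+1}\prod_{j,k}\tilde W_{j,k}.$$
Since $t\le e^{t-1}$, the product is at most $e^{\mathcal B/2-3q/8}$. Thus $\mathcal D\le C_ne^{-3q/8}$, with $C_n$ independent of $L$. Hence $\int q\mathcal D\,d\mathfrak m$ is bounded independently of $L$ and $i$.

Fix $L$ larger than twice this bound. Then for some $j<L$, the integral of $\mathcal D$ over the degenerate set of $Z_j$ is at most $\frac12$. Put
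$$u=L^{-j}Z_j:M\to\mathbb T^n .$$
This map is homotopic to $F$ and is 1-Lipschitz for $\gamma$.

Let $\mathsf G$ be the Gram matrix, for $g$, of all the forms $\omega_{\cdot,\cdot}$. Put
$$\mathcal G(K)=\big\{|\mathsf G|\le K,\ \ \phi\ge1/K,\ \ \det\langle du_k,du_l\rangle_g\ge1/K\big\}.$$
Where $\mathcal D>0$, all the $W_{\cdot,\cdot}$ and $\phi^{-1}$ are bounded. So for a fixed large $K$, the set $\mathcal G=\mathcal G(K)$ satisfies
$$\int_{M\setminus\mathcal G}\mathcal D\,d\mathfrak m\le\tfrac12. \tag{3.8}$$

On $\mathcal G^+=\mathcal G(2K)$ all our metrics are uniformly equivalent, and $u$ is a local diffeomorphism with $du$ and its inverse bounded. Each graph step changes the Levi-Civita connection by $\nabla\omega\otimes\omega^\sharp/W^2$. By induction, $|\nabla^g\omega_{\cdot,\cdot}|^2\le Ca$ on $\mathcal G^+$. By (3.5) and (3.6), the map $\Theta=(\mathsf G,\phi,\log v)$ therefore satisfies
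$$\int_{\mathcal G^+}|d\Theta|^2\,d\mathfrak m\le C\varepsilon. \tag{3.9}$$

## 4. Sheets

For $E\subset\mathcal G^+$ let $N_E(y)=\#(E\cap u^{-1}(y))$. This function is integer valued, its integral is comparable to $\mathfrak m(E)$, and its total variation is at most $C\operatorname{Per}(E)$.

Fix $\rho_0>0$ such that every point whose $\Theta$-value is within $2\rho_0$ of $\Theta(\mathcal G)$ lies in $\mathcal G^+$. Take a cubical grid of mesh $\varepsilon^{1/4}$ in the target of $\Theta$. Consider the preimages $E$ of the cells within $\rho_0$ of $\Theta(\mathcal G)$. By (3.9) and the coarea formula, for a suitable translate of the grid their total perimeter is $O(\varepsilon^{1/4})$.

If $\int N_E\le\frac12$, then $N_E$ vanishes on half of $\mathbb T^n$, and the Poincaré inequality gives $\mathfrak m(E)\le C\operatorname{Per}(E)$. Such sets $E$ therefore have total measure $o(1)$. The number of other cells is bounded.

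Group these other cells into clusters whose diameters tend to zero and whose mutual distances stay bounded below. Keep the clusters whose distance to $\Theta(\mathcal G)$ tends to zero. For each of them choose a point $\Theta_0$ in it and put
$$P=\{|\Theta-\Theta_0|<\delta\},$$
where $\delta\to0$ sufficiently slowly. We obtain finitely many disjoint open sets $P\subset\mathcal G^+$ with the following properties.

- **(P1)** They cover $\mathcal G$ up to measure $o(1)$.
- **(P2)** Each supports a cutoff, a function of $|\Theta-\Theta_0|$, which has Dirichlet energy $o(1)$ and equals $1$ on all but measure $o(1)$ of $P$.
- **(P3)** In the local coordinates $u$ on $P$, the coefficients of $g$ and $\gamma$, and the function $\bar w$, converge uniformly to constants. Their first derivatives are $O(|d\Theta|)$. The oscillation of $\log v$ on $P$ tends to zero.

Property (P3) holds because these coefficients and $\bar w$ are smooth functions of $(\mathsf G,\phi)$. We give $P$ the flat metric $u^*e$, where $e$ is the constant limit of $\gamma$.

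Let $\tilde M\to M$ be the $\mathbb Z^n$-cover induced by $u$, with proper lift $u:\tilde M\to\mathbb R^n$. *Locally* will mean over each fixed bounded subset of $\mathbb R^n$. A sequence of sets is *null* if its measure tends to zero locally.

A *piece* is a sequence of open subsets $Q$ of the lift of one $P$, together with locally Lipschitz functions $\chi_Q:\tilde M\to[0,1]$ supported in $Q$, such that $Q\setminus\{\chi_Q=1\}$ is null and the Dirichlet energy of $\chi_Q$ tends to zero locally. The lift of each $P$ is a piece.

Suitable superlevel sets of $\chi_Q$ have perimeter tending to zero locally. Hence $N_Q$ subconverges in $L^1_{loc}$ to a constant integer, the *multiplicity* of $Q$. It is zero exactly when $Q$ is null.

A *sheet* is a piece of positive multiplicity with the following property.

> **(∗)** Along any subsequence, uniformly bounded locally Lipschitz functions on $Q$ whose energy tends to zero locally subconverge, locally in measure, to a constant.

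**Lemma 6.** Up to null sets, the union of the lifts of the sets $P$ is a finite disjoint union of sheets. The group $\mathbb Z^n$ permutes these sheets up to null sets.

*Proof.* Suppose $f$ violates (∗) on a piece $Q$. Pass to a subsequence along which the distribution of $f$ over each ball $B(0,l)$, $l\in\mathbb N$, converges. Choose $t$ which is not an atom of any limit distribution, and such that one of them has mass on both sides of $t$.

Then $Q\cap\{f>t\}$ and $Q\cap\{f<t\}$ are pieces. Their cutoffs are $\chi_Q\min\{1,(\pm(f-t)/\eta-1)_+\}$, with $\eta\to0$ slowly. Their multiplicities are positive and add up to that of $Q$. So the splitting process terminates.

If $Q$ and $Q'$ are sheets, apply (∗) to $\chi_{Q'}|_Q$ and to $\chi_Q|_{Q'}$. The limits can only be $0$ or $1$. So along a subsequence the two sheets coincide or are disjoint, up to null sets. Translates of sheets are sheets, and a diagonal argument gives the last claim. ∎

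## 5. Solving equations on a sheet

On a branched cover of Euclidean space, solutions of $U-\Delta U=h$ typically have unbounded gradient at the branch locus. Then $\nabla U$ cannot be cut off there at small cost. The next proposition shows that on some sheet it can, at any prescribed slowly varying scale $\ell$. It also shows that sheets exist.

**Proposition 7.** Fix an integer $b\ge1$ and a cube $\mathcal C\subset\mathbb R^n$ of side $b$. Put $M'=\tilde M/b\mathbb Z^n$. Let $\ell=\ell_i:M'\to(0,1]$ be smooth with $|d\ell|_\gamma\le\frac14$. Let $h=h_i$ be measurable on $M'$ with $|h|\le1$.

Along a subsequence there are a sheet $Q$, smooth functions $U$, and locally Lipschitz $\chi:\tilde M\to[0,1]$ supported in $Q$, with the following property. Put $\mathcal N=1+\ell^{-2}|U|+\ell^{-1}|\nabla U|$. Then, integrating over $Q\cap u^{-1}(\mathcal C)$,
$$\int\chi^2\mathcal N^2\le Cb^n,\qquad\int\Big[(1-\chi)+\ell^2|\nabla\chi|^2\mathcal N^2+\chi^2\big(\ell^{-2}U-\Delta U-h\big)^2\Big]\to0. \tag{5.1}$$
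Here $\Delta$ is the flat Laplacian of $Q$, and $C$ is independent of $b,\ell,h$.

*Proof.* By approximation in $L^2$ we may assume that $h$ is smooth.

**One more graph.** On $(M',\gamma,\bar w)$, solve (3.2) with $\theta=0$, $\tau=\ell^{-2}$ and $\sigma=\sqrt\varepsilon\,h$. Let $f,W,X,A,\gamma',w'$ be the resulting quantities. Put $\kappa=\sigma/W$ and $Y=\kappa X$. Since $|X|_{\gamma'}=|df|_\gamma$, we have $|Y|_{\gamma'}\le\sqrt\varepsilon$. Also
$$(\operatorname{div}X)^2+2X(\operatorname{div}X)=\tau^2f^2-\kappa^2-2\operatorname{div}Y+2\tau|df|^2/W+2fX(\tau).$$
The bound on $d\ell$ gives $|2fX(\tau)|\le\frac12\tau^2f^2+\frac12\tau|df|^2/W$. Moreover $\tau|df|^2/W\ge\varepsilon(W-1)$. Put
$$a'=|A|^2+\tfrac12\tau^2f^2+\tfrac12\tau|df|^2/W .$$
Then (3.1) gives
$$S(\gamma',w')\ge S(\gamma,\bar w)+a'-2\operatorname{div}Y+\varepsilon(W-2).$$

**One more weight.** Solve
$$-4\Delta^{\gamma'}_{w'}\phi'+(a'-2\operatorname{div}Y+3\varepsilon)\phi'=\varepsilon .$$
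The quadratic form of this operator is at least $\int(2|d\phi'|_{\gamma'}^2+a'\phi'^2+\varepsilon\phi'^2)\phi^2d\mathfrak m$. So the solution exists, is positive, and satisfies
$$\int_{M'}(2|d\phi'|^2_{\gamma'}+a'\phi'^2)\,\phi^2d\mathfrak m\le Cb^n\varepsilon. \tag{5.2}$$
By (2.1) and (3.7),
$$S(\gamma',w'+2\log\phi')\ge\varepsilon(\mathcal B+W+1/\phi'-3n-7).$$

**Locating a sheet.** Apply Theorem 3 with this metric and weight, with $s=1/\varepsilon$, to the 1-Lipschitz lift $M'\to\mathbb R^n/bL^L\mathbb Z^n$ of $Z_L$. We have $d\mathrm{vol}_{\gamma'}=L^{nL}W\prod\tilde W_{j,k}\,d\mathfrak m$. Hence
$$b^n\le\int_{\{W+1/\phi'\le3n+8-\mathcal B\}}\mathcal D\,d\mathfrak m .$$
Recall that $\mathcal B\ge-C$ and $\mathcal D\le C_n$. By (3.8), there is a constant $C_1$ such that $W+1/\phi'\le C_1$ on a subset of the lift of $\mathcal G$ of measure at least $cb^n$.

Let $\chi_1$ be a fixed Lipschitz function of $W+1/\phi'$, equal to $1$ on $[0,C_1]$ and to $0$ beyond $2C_1$. Put $U=f/\sqrt\varepsilon$. By (5.2),
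$$\int_{\mathcal G^+\cap\{W+1/\phi'\le2C_1\}}\big(\varepsilon^{-1}|\nabla\chi_1|^2+\mathcal N^2+|\nabla^2_\gamma U|^2\big)\le Cb^n, \tag{5.3}$$
where the integral is taken in $M'$. By (P1) and Lemma 6, $\chi_1=1$ on a subset of definite measure of some sheet $Q$ over $\mathcal C$. By (∗), $\chi_1\to1$ locally in measure on $Q$.

**The cutoff.** Let $J=J_i\to\infty$ slowly. Let $\beta$ equal $1$ on $[0,J]$, equal $2-\log t/\log J$ on $[J,J^2]$, and vanish beyond $J^2$. Put $\chi=\chi_Q\chi_1\beta(\mathcal N)$. Then (5.3) gives the first estimate in (5.1), and also $\int(1-\chi)\to0$.

Since $\ell|\nabla\mathcal N|\le C(\mathcal N+|\nabla_\gamma^2U|)$,
$$\ell|\nabla\chi|\mathcal N\le J^2|\nabla(\chi_Q\chi_1)|+C\chi_1(\mathcal N+|\nabla_\gamma^2U|)/\log J .$$
The right side tends to zero in $L^2$.

Finally, equation (3.2) reads
$$\Delta^\gamma_{\bar w}U-\nabla^2_\gamma U(X,X)=W\ell^{-2}U-h .$$
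Where $\chi>0$ we have $|df|\le C\sqrt\varepsilon J^2\to0$. So by (P3),
$$|\ell^{-2}U-\Delta U-h|\le o(1)(\mathcal N+|\nabla^2_\gamma U|)+CJ^2|d\Theta|$$
there. By (5.3) and (3.9), this tends to zero in $L^2$. ∎

## 6. There is an unbranched sheet

**Proposition 8.** Some sheet has multiplicity one.

*Proof.* Suppose that every sheet has multiplicity at least two. We will find harmonic oscillators on each sheet with an eigenvalue inside the Euclidean spectral gap $(0,2)$. Proposition 7 will show that this is impossible.

**Step 1: oscillators.** Let $Q$ be a sheet, $y\in\mathbb R^n$ and $0<r\le1$. Use the local coordinates $z=(u-y)/r$, written in an $e$-orthonormal basis, and the measure $dz$. Put $D_k=\partial_k+z_k$ and $D_k^*=-\partial_k+z_k$. Consider
$$\mathcal H_{y,r}=\sum_kD_k^*D_k=-\Delta_z+|z|^2-n$$
on $Q$ with Dirichlet conditions. Its spectrum is discrete and nonnegative. Its second eigenvalue $\lambda_2(y,r)$, counted with multiplicity, is continuous in $r$.

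A normalized eigenfunction $\psi$ with eigenvalue at most $1$ satisfies
$$\int|z|^2\psi^2\le n+1,\qquad|\psi|\le C_n. \tag{6.1}$$
For the second bound, let $\varrho(z)$ be the sum of $\psi^2$ over the fibre above $z$. Testing the equation with $\psi$ times pulled-back test functions gives $\Delta\varrho\ge-2(n+1)\varrho$ weakly on $\mathbb R^n$. Since $\int\varrho=1$, the mean value inequality bounds $\varrho$.

**Step 2: a critical scale.** There is $\mu\in(0,1]$ such that $\lambda_2(y,1)\ge\mu$ for all sheets, all $y\in[0,1]^n$ and all large $i$.

Otherwise there would be two orthonormal eigenfunctions $\psi$ with eigenvalues tending to zero. The functions $e^{|z|^2/2}\psi$ are locally bounded, and their energy tends to zero locally. By (∗), applied to their arctangents, they subconverge to constants. Together with (6.1), this contradicts orthonormality.

On the other hand, if $y$ has two preimages in $Q$, then $\lambda_2(y,r)\to0$ as $r\to0$, for fixed $i$. This follows by placing a cut-off Gaussian at each preimage. Since the multiplicity is at least two, such points $y$ fill at least half of $[0,1]^n$. For each of them there is $r(y)\in(0,1]$ with $\lambda_2(y,r(y))=\mu$.

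**Step 3: choice of $\ell$ and $h$.** Fix a large number $\Lambda$. The constants below do not depend on it. By Vitali's lemma, each sheet has a finite disjoint family of balls $B(y_j,2\Lambda r_j)$, with $r_j=r(y_j)$ and
$$\sum_j r_j^n\ge c\Lambda^{-n}.$$
Let $\psi_j$ be a normalized eigenfunction of $\mathcal H_{y_j,r_j}$ with eigenvalue $\mu$.

Translate each sheet, with its balls and eigenfunctions, by an element of its stabilizer in $\mathbb Z^n$. This changes the sheet only by a null set. The stabilizers have finite index. So we can arrange that all the balls, for all sheets, are disjoint and lie inside a cube $\mathcal C$ of integer side $b\le C\Lambda$.

Choose a smooth $b\mathbb Z^n$-periodic function $\ell:\mathbb R^n\to(0,1]$ which equals $r_j$ on $B(y_j,\Lambda r_j)$ and has gradient at most $C/\Lambda$. To construct it, interpolate to a small constant outside the doubled balls. Pull it back by $u$.

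On the part of each sheet over one of its own balls $B(y_j,\Lambda r_j)$, put
$$h=(1-\Delta_z)\psi_j=(n+1+\mu-|z|^2)\psi_j .$$
Put $h=0$ elsewhere over $\mathcal C$. Then $|h|\le C\Lambda^2$.

Apply Proposition 7 to $h/(C\Lambda^2)$ and multiply $U$ by $C\Lambda^2$. On the resulting sheet, average (5.1) over the balls with weights $r_j^n$. This gives one ball with the following property. Put $f=r_j^{-2}U$, $\psi=\psi_j$, $\xi=f-\psi$ and $\mathcal N=1+|f|+|\nabla_zf|$. Then, in the coordinates $z$, on $Q\cap\{|z|<\Lambda\}$,
$$\int\chi^2\mathcal N^2\le C\Lambda^{2n+4},\qquad\int\Big[(1-\chi)+|\nabla\chi|^2\mathcal N^2+\chi^2\big((1-\Delta)\xi\big)^2\Big]\to0. \tag{6.2}$$

**Step 4: $f$ is close to $\psi$.** Let $\eta=(e^{-|z|/2}-e^{-\Lambda/2})_+$, so that $|\nabla\eta|^2\le\frac12\eta^2+\frac12e^{-\Lambda}$. Integration by parts gives
$$\int|\nabla(\eta\chi\xi)|^2+(\eta\chi\xi)^2=\int\eta^2\chi^2\xi\,(1-\Delta)\xi+\int|\nabla(\eta\chi)|^2\xi^2 .$$
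By (6.1) and (6.2), the right side is at most $\frac12\int(\eta\chi\xi)^2+C\Lambda^{2n+4}e^{-\Lambda}+o(1)$. Hence
$$\int_{|z|<\Lambda/2}\chi^2(\xi^2+|\nabla\xi|^2)\le C\Lambda^{2n+4}e^{-\Lambda/2}+o(1). \tag{6.3}$$

**Step 5: the contradiction.** Let $\zeta(z)$ be a cutoff equal to $1$ for $|z|\le\Lambda/4$, vanishing for $|z|\ge\Lambda/2$, with $|\nabla\zeta|\le C/\Lambda$. Put $\vartheta=\zeta\chi$, which has compact support in $Q$. Write $\mathcal H=\mathcal H_{y_j,r_j}$. All norms below are $L^2$ norms, and $\approx$ means equality up to $C/\Lambda+o(1)$.

We have $\|D\psi\|^2=\mu$ and
$$(\mathcal H-\mu)f=(1-\Delta)\xi+(|z|^2-n-1-\mu)\xi .$$
So (6.1)–(6.3) give
$$\|\vartheta f\|\approx1,\qquad\|\vartheta(\mathcal H-\mu)f\|\approx0,\qquad\big\||\nabla\vartheta|(|f|+|Df|)\big\|\approx0 .$$
Put $Y_k=\vartheta D_kf$. One integration by parts, and the fact that the $D_k$ commute, give
$$\|Y\|^2\approx\mu,\qquad\Big\|\sum_kD_k^*Y_k\Big\|^2\approx\mu^2,\qquad\|D_kY_l-D_lY_k\|\approx0 .$$
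The field $Y$ is Lipschitz with compact support in $Q$, and $[D_k,D_l^*]=2\delta_{kl}$. Hence
$$\Big\|\sum_kD_k^*Y_k\Big\|^2+\sum_{k<l}\|D_kY_l-D_lY_k\|^2=2\|Y\|^2+\sum_{k,l}\|D_kY_l\|^2 .$$
It follows that $\mu^2\ge2\mu-C/\Lambda$. Since $\mu\in(0,1]$ was fixed before $\Lambda$, this is false for large $\Lambda$. ∎

## 7. Proof of the main results

The following lemma is of the type introduced in [DS]. We include a short proof.

**Lemma 9.** Let $T$ be a flat $n$-torus, $n\ge3$. Let $Y_i\subset T$ be open sets with $\operatorname{vol}(T\setminus Y_i)\to0$ and $\mathcal H^{n-1}(\partial Y_i)\to0$. Then there are compact connected smooth domains $Y_i'\subset Y_i$ with the same two properties and with $\sup|d_{Y_i'}-d_T|\to0$.

*Proof.* Fix a small $\delta>0$. Cover $\partial Y$ by finitely many balls with $\sum r_j^{n-1}=o(1)$. This has two consequences. First, the translates of a fixed segment that are not contained in $Y$ form a set of measure $o(1)$. Second, there is a Lipschitz cutoff $\chi$, compactly supported in $Y$, with $\int(|\nabla\chi|+1-\chi)=o(1)$.

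Choose a finite $\delta$-net $\mathcal P\subset T$. Choose a finite union $\mathcal L$ of segments which contains a minimizing geodesic between any two net points, and in which every point is within $2\delta$ of $\mathcal P$ along $\mathcal L$. By averaging over translations, we may assume that $\mathcal L\subset Y$ and that the intrinsic distance $\rho$ from $\mathcal P$ in $Y$ is at most $\delta$ outside a set of measure $o(1)$.

The function $\chi\min\{1,(3-2\rho/\delta)_+\}$ tends to $1$ in $W^{1,1}(T)$. Mollify it and choose a regular superlevel set by the coarea formula. This gives a compact smooth domain $Y''\subset\{\rho<2\delta\}$ whose boundary area and complementary volume are $o(1)$.

Choose a finite $\delta$-net in each component of $Y''$, for its own length metric. Join each of these points to $\mathcal P$ by a polygonal path in $Y$ of length less than $2\delta$. After a small perturbation of $Y''$, these paths and $\mathcal L$ are transverse to $\partial Y''$. Let $Y'\subset Y$ be a thin smooth regular neighbourhood of the union of $Y''$, $\mathcal L$ and the paths.

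Since $n\ge3$, the added boundary area can be made arbitrarily small. Every point of $Y'$ is within $4\delta$ of $\mathcal P$ inside $Y'$. Hence $d_T\le d_{Y'}\le d_T+16\delta$. Finally, let $\delta\to0$ slowly. ∎

### Proof of Theorem 1

**The embedding.** Let $Q$ be a sheet of multiplicity one, lying over $P$. Let $\Gamma\subset\mathbb Z^n$ be its stabilizer, which has finite index by Lemma 6. Give $T=\mathbb R^n/\Gamma$ the constant metric that is the limit of $g$ on $P$.

Choose $\zeta\ge0$ in $C_c^\infty(\mathbb R^n)$ whose $\Gamma$-translates sum to $1$. With $t$ denoting deck transformations, put
$$\bar\chi=\sum_{t\in\Gamma}\big((\zeta\circ u)\chi_Q\big)\circ t,\qquad\hat\chi=\bar\chi\prod_{0\ne t\in\mathbb Z^n/\Gamma}(1-\bar\chi\circ t).$$
Both functions are $\Gamma$-invariant and supported over $P$. By Lemma 6, both differ from $1_Q$ by $o(1)$ locally in measure, and their energy tends to zero locally.

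By the coarea formula, choose $s\in(\frac12,\frac34)$ so that $O=\{\hat\chi>s\}/\Gamma$ has boundary of $\mathcal H^{n-1}$-measure $o(1)$. Since $s>\frac12$, the set $\{\hat\chi>s\}$ is disjoint from its translates by $\mathbb Z^n\setminus\Gamma$. So $O$ embeds in $P\subset M$.

The map $u:O\to T$ is a local diffeomorphism whose counting function tends to $1$ in $L^1$. That function is locally constant off the compact set $u(\partial O)$. Let $Y$ be the set of points outside $u(\partial O)$ with exactly one preimage. Then $Y$ is open and $\partial Y\subset u(\partial O)$, so Lemma 9 applies. Put
$$\Omega=O\cap u^{-1}(Y'),\qquad\iota=u|_\Omega .$$
Let $c_i$ be any value of $v^{4/(n-2)}$ on $P$. By (P3), condition (b) holds for $c_ig_i$. Lemma 9 then gives (a) and (c). The homotopy statement holds because $u$ is homotopic to $F$.

**No rescaling.** Suppose that $\operatorname{vol}(g_i)$ and $\int|dF_i|^p$ are bounded, with $p>n$. Then no initial scaling is needed, and $V^{n/2}$ is uniformly integrable. Test (3.4) with $(v-k)_+$ and use Young's inequality. This gives
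$$\mathfrak m\{v>2k\}\le C\int_{\{v>k\}}V^{n/2}\,d\mathrm{vol}_{g_i}.$$
By (3.5), $\operatorname{vol}_{g_i}\{v>k\}\le Ck^{-2n/(n-2)}$. So the right side is uniformly small for large $k$. Since $\mathfrak m(P)\ge c$ and $v\ge1$, the constants $c_i$ subconverge to a finite positive limit. Absorb this limit into the metric of $T$. ∎

### Proof of Corollary 2

The comass norm on $H^1$ is dual to the stable norm on $H_1$ [G2, Ch. 4]. By Mahler's transference theorem and basis reduction [C, Chs. V, VIII], the lattice $H^1(M_i;\mathbb Z)$ has a basis represented by smooth closed forms of sup norm at most $C_n/\sigma_0$. Integrating these forms gives uniformly Lipschitz maps $F_i$ of degree $\pm1$. So Theorem 1 applies with $c_i=1$.

If the Cheeger constants are bounded below, then $\min\{\operatorname{vol}\Omega_i,\operatorname{vol}(M_i\setminus\Omega_i)\}\to0$ by (a). Since $\operatorname{vol}\Omega_i\to\operatorname{vol}T>0$, the excised volume tends to zero. ∎

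### Measured Gromov–Hausdorff and intrinsic flat convergence

Conditions (a)–(c) say that the $\iota_i$ are $o(1)$-isometries whose pushforward measures converge to $\mathrm{vol}_T$. This is measured Gromov–Hausdorff convergence.

By (c), the spaces $\Omega_i$ and $T$ embed isometrically in $\ell^\infty$ so that $x$ and $\iota_i(x)$ are uniformly $o(1)$ apart. Orient $T$ compatibly with $\iota_i$. The straight-line homotopy from $x$ to $\iota_i(x)$ bounds the flat distance between the two currents by
$$o(1)\big(\operatorname{vol}\Omega_i+\operatorname{area}\partial\Omega_i\big)+\operatorname{vol}(T\setminus\iota_i\Omega_i).$$
This tends to zero, which gives intrinsic flat convergence.
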